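\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\C}{\boldsymbol{C}}
\newcommand{\Z}{\boldsymbol{Z}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\inner}[2]{\langle{#1},{#2}\rangle}
\newcommand{\eps}{\varepsilon}

\title[Embedded ends of flat fronts]{Embedded ends of flat fronts in the 3-sphere\\ and a question of Spivak}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Euclidean plane can be isometrically embedded in Euclidean $3$-space and in hyperbolic $3$-space. We prove that it has no smooth injective isometric immersion into the $3$-sphere, which answers a question of Spivak. No bound on the mean curvature is assumed. More generally, a complete flat front in the $3$-sphere with an embedded end must be a cylinder foliated by closed asymptotic curves. It follows that every complete embedded flat surface in the $3$-sphere is a torus or a cylinder. The obstruction is global: every bounded plane domain does embed isometrically.
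\end{abstract}
\maketitle

\section{Introduction}

A smooth map $f$ from a connected surface $M^2$ into a $3$-dimensional space form is a \emph{front} if it has a unit normal field $\nu$ such that $(f,\nu)$ is an immersion. A front is \emph{flat} if, near each point, one of its parallel surfaces is a flat immersion. It is \emph{complete} if its first fundamental form agrees with a complete Riemannian metric outside a compact set. This is the setting in which Kokubu, Rossman, Saji, Umehara and Yamada \cite{KRSUY} studied the singularities of flat surfaces. We call an end of $f$ \emph{embedded} if $f$ is injective on some neighborhood of that end.

In two of the three space forms, embedded ends play a central part in the global theory. In $H^3$, Kokubu, Umehara and Yamada \cite{KUY} characterized the embeddedness of regular ends by equality in an Osserman-type inequality, and constructed complete flat fronts with any number of embedded ends. In $\R^3$, Murata and Umehara \cite{MU} proved a four-vertex-type theorem for complete flat fronts with embedded ends. In both spaces the Euclidean plane itself is embedded, as a horosphere and as an affine plane.

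In the unit sphere $S^3$, even this last point has been unsettled. Bianchi \cite{B} found that a flat surface in $S^3$ is locally the quaternionic product of two curves. Spivak \cite{S} gave the global version of this description in 1975. His discussion left two well-known problems: to describe the flat tori, and to decide whether the Euclidean plane can be isometrically embedded in $S^3$. The tori were classified by Kitagawa \cite{K1} and Weiner \cite{W}. Embeddedness was studied by Kitagawa \cite{K2} and by Dadok and Sha \cite{DS}, who showed that an embedded flat torus is invariant under the antipodal map. The conjecture that every immersed flat torus has extrinsic diameter $\pi$ (see \cite{KU}) has been settled in a recent preprint \cite{Rig}. The problem of the plane is recorded as open in \cite{AGM} and \cite{G}. We shall solve it:

\begin{theorem}\label{thm:main}
There is no injective isometric immersion of the Euclidean plane into $S^3$. Moreover, a complete flat surface with an injective isometric immersion into $S^3$ is a torus or a cylinder.
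\end{theorem}

All maps here are of class $C^\infty$. Tori and cylinders do occur (Example~\ref{ex:hopf}). As in Hilbert's theorem on the hyperbolic plane, no compact piece carries the obstruction: Euclidean discs of every radius embed isometrically in $S^3$ (Example~\ref{ex:disc}). We obtain Theorem~\ref{thm:main} from a result which allows singularities and requires injectivity only at one end:

\begin{theorem}\label{thm:front}
Let $f\colon M^2\to S^3$ be a complete flat front with at least one embedded end. Then $M^2$ is a cylinder, and one of the two families of asymptotic curves of $f$ consists of closed curves.
\end{theorem}

Both theorems reduce to a statement about pairs of curves. Regard $S^3$ as the group of unit quaternions, and let $V$ be the plane spanned by $i$ and $j$. We call a pair of curves $a(s)$, $b(t)$ in $S^3$ a \emph{Bianchi pair} if
\begin{equation}\label{eq:XY}
  X:=a^{-1}a'\qquad\text{and}\qquad Y:=b'b^{-1}
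\end{equation}
are unit vectors in $V$. We say that $X$ \emph{converges in the mean} to $w$ if $\int_s^{s+1}|X-w|\to0$ as $s\to\infty$.

\begin{proposition}\label{prop:quadrant}
Let $(a,b)$ be a Bianchi pair such that $f(s,t)=a(s)b(t)$ is an injective immersion of $[0,\infty)^2$. Then there is a unit vector $w\in V$ such that $X$ converges in the mean to $w$ and $Y$ converges in the mean to $-w$.
\end{proposition}

The idea is as follows. By compactness, both curves return very close to themselves. Each return produces two nearby sheets of the surface. In Section~\ref{sec:return} we show that the gap produced by a return of $a$ can be varied continuously from an arbitrarily small size to a definite size; otherwise the Hopf fibration would have a section. In Section~\ref{sec:gate} we show that this gap must then at some moment match one produced by $b$, so that two sheets meet. This use of the order of nearby sheets is in the spirit of the Poincar\'e--Bendixson theorem and of the theory of codimension one foliations.

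The main difficulty is that the angle between $X$ and $Y$ need not stay away from $0$ and $\pi$. Equivalently, the mean curvature may be unbounded. Limits of sheets can then be creased, or can collapse to a great circle. Creases are allowed throughout Section~\ref{sec:gate}. Collapse is treated in Section~\ref{sec:collapse} by a rotation index argument.

\section{Flat fronts in $S^3$}\label{sec:front}

In this section we deduce the two theorems from Proposition~\ref{prop:quadrant}.

\subsection{Preliminaries}
For a Bianchi pair $(a,b)$, set
\begin{equation}\label{eq:rep}
  f(s,t)=a(s)b(t),\qquad \nu(s,t)=a(s)\,k\,b(t).
\end{equation}
Then $df=a(X\,ds+Y\,dt)b$ and $d\nu=a(X\,ds-Y\,dt)kb$. Hence $\nu$ is a unit normal field, and
\begin{equation}\label{eq:sasaki}
  \inner{df}{df}+\inner{d\nu}{d\nu}=2(ds^2+dt^2).
\end{equation}
The front $f$ is singular exactly where $X(s)$ and $Y(t)$ are parallel. Its coordinate curves are its asymptotic curves.

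\begin{fact}[Bianchi \cite{B}; see \cite{S}, \cite{K1}]\label{fact:bianchi}
A flat immersion into $S^3$, together with its unit normal field, is locally of the form \eqref{eq:rep}.
\end{fact}

The global form below is standard for immersions; for fronts compare \cite{KU}.

\begin{lemma}\label{lem:global}
Let $f\colon M^2\to S^3$ be a complete flat front, or a complete flat immersion of a possibly non-orientable surface. Then $M^2=\R^2/\Gamma$ for a discrete group $\Gamma$ of translations, and up to congruence the lift of $f$ to $\R^2$ has the form \eqref{eq:rep}.
\end{lemma}

\begin{proof}
The parallel surfaces of \eqref{eq:rep} are $ae^{rk}b$, and $(ae^{rk},b)$ is again a Bianchi pair. So Fact~\ref{fact:bianchi} holds for flat fronts. The metric \eqref{eq:sasaki} is flat and complete. The two coordinate foliations are globally defined, since their leaves are the level curves of $\nu f^{-1}=aka^{-1}$ and $f^{-1}\nu=b^{-1}kb$. Thus $(s,t)$ extend to coordinates identifying the universal cover with $\R^2$. On $\R^2$, the maps $f_sf^{-1}$ and $\nu f^{-1}$ depend only on $s$, and $f^{-1}f_t$ and $f^{-1}\nu$ depend only on $t$. If we arrange that $f(0,0)=1$ and $\nu(0,0)=k$, then \eqref{eq:rep} holds with $a=f(\cdot,0)$ and $b=f(0,\cdot)$.

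A deck transformation preserves the metric and both foliations, so it has the form $(s,t)\mapsto(\pm s+s_0,\pm t+t_0)$. Since it preserves $f$, there is a constant $q\in S^3$ with
\begin{equation}\label{eq:deck}
  a(\pm s+s_0)=a(s)q,\qquad b(\pm t+t_0)=q^{-1}b(t).
\end{equation}
If the first sign were negative, we would get $q=1$ and then $a'(s_0/2)=0$, which is impossible. The same applies to the second sign.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and \ref{thm:front}}

\begin{corollary}\label{cor:half}
The product of a Bianchi pair is never an injective immersion of the half-plane $[0,\infty)\times\R$.
\end{corollary}

\begin{proof}
Suppose that it is. Apply Proposition~\ref{prop:quadrant} to $(a(s),b(t))$ and to $(a(s),b(-t))$. The vector $w$ is the same in both cases, so $w$ and $-w$ both lie in the closure of $Y(\R)$. Since $\det(X(s),Y(t))$ has a constant sign, $\det(X(s),w)=0$ for all $s\ge0$. Then $X$ is constant and $a$ is periodic, a contradiction.
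\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:front}]
The singular set of $f$ is compact. So Corollary~\ref{cor:half} shows that $\Gamma$ is not trivial. As $M^2$ is not compact, $\Gamma$ is generated by one vector $(s_0,t_0)$, and we must show that $s_0t_0=0$.

Suppose not. The embedded end gives a $\Gamma$-invariant half-plane $H$ such that $f$ is an injective immersion of $H/\Gamma$. Since $\nu$ is $\Gamma$-invariant, the quaternion $q$ in \eqref{eq:deck} commutes with $k$. Hence $X(s+s_0)=q^{-1}X(s)q$ is obtained from $X(s)$ by a fixed rotation of $V$. But $H$ contains a half-line on which $t$ is constant. Along it $X$ is never parallel to $Y(t)$, so a continuous argument of $X$ is bounded there. The rotation is therefore trivial, and $q=\pm1$. It follows that $f(s+2s_0,t)=f(s,t)$. Since $(2s_0,0)\notin\Gamma$, this contradicts injectivity on $H/\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
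By Lemma~\ref{lem:global} the surface is a plane, a cylinder or a torus. In particular it is orientable, so the immersion is a front. Theorem~\ref{thm:front} excludes the plane.
\end{proof}

\section{Returns of an asymptotic curve}\label{sec:return}

From here to the end of Section~\ref{sec:collapse}, the pair $(a,b)$ satisfies the hypothesis of Proposition~\ref{prop:quadrant}. The hypothesis is preserved if $a$ is multiplied by a constant on the left, or $b$ by a constant on the right. It is also preserved by the exchange
\begin{equation}\label{eq:swap}
  (a,b)\longmapsto(b^{-1},a^{-1}),\qquad (X,Y)\longmapsto(-Y,-X).
\end{equation}

\subsection{Preliminaries}
The curves $a$ and $b$ are injective, so neither $X$ nor $Y$ is constant. Choose unit vectors $e_1$ and $e_2$ in the interiors of the arcs traced by $X$ and $Y$, respectively. Then $X$ is never parallel to a vector near $e_2$, and $Y$ is never parallel to a vector near $e_1$. In this section and the next we change parameters, in a bi-Lipschitz way, so that \eqref{eq:XY} becomes
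\[
  X(s)=e_1+\alpha(s)e_2,\qquad Y(t)=e_2+\beta(t)e_1
\]
with $\alpha$ and $\beta$ bounded. To have a margin, we let both parameters range over $[-2,\infty)$. Since $f$ is an immersion, $\alpha(s)\beta(t)<1$. Denoting infima by $\alpha_-,\beta_-$ and suprema by $\alpha_+,\beta_+$, we have
\begin{equation}\label{eq:cones}
  \alpha_-<0<\alpha_+,\quad \beta_-<0<\beta_+,\quad
  \alpha_+\beta_+\le1,\quad \alpha_-\beta_-\le1 .
\end{equation}
Positive constants $c$, $C$, and those implied by $O(\cdot)$, depend only on these data.

An \emph{$a$-arc} is a Lipschitz curve $A$ in $S^3$ such that $A^{-1}A'=e_1+\alpha_Ae_2$ almost everywhere, where $\alpha_A$ takes values in $[\alpha_-,\alpha_+]$. A \emph{$b$-arc} $B$ is defined in the same way by $B'B^{-1}=e_2+\beta_Be_1$. By the Arzel\`a--Ascoli theorem and weak compactness of the coefficients, the arcs of each kind on a compact interval form a compact set under uniform convergence.

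Let $\pr$ be the orthogonal projection of the quaternions onto $V$, and set $z=\inner{\cdot}{k}$. We use $(\pr,z)$ as a chart of $S^3$ near $1$. If $A(0)=B(0)=1$, then
\begin{equation}\label{eq:model}
  \pr\bigl(A(\sigma)B(\tau)\bigr)
  =\bigl(\sigma+y(\tau)\bigr)e_1+\bigl(\tau+x(\sigma)\bigr)e_2+O(\sigma^2+\tau^2),
\end{equation}
where $x(\sigma)=\int_0^\sigma\alpha_A$ and $y(\tau)=\int_0^\tau\beta_B$.

Fix a small $r_0>0$. A \emph{sheet} is a product $G(\sigma,\tau)=A(\sigma)B(\tau)$ of an $a$-arc and a $b$-arc on a rectangle $R=[-r,r]\times[-\delta,\delta]$, where $r$, $\delta$, $|A(0)-1|$ and $|B(0)-1|$ are at most $r_0$. It is \emph{regular} if $A$ is a left translate of a piece of $a$, and $B$ is a right translate of a piece of $b$. It \emph{covers} an open disc $D\subset V$ if the loop $\pr G(\partial R)$ misses $D$ and has winding number $\pm1$ about it. A \emph{sheet over $D$} is a uniform limit of regular sheets which cover $D$.

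\begin{lemma}\label{lem:sheet}
If $r_0$ is small enough, the following hold.
\begin{enumerate}
\item The part of a sheet over $D$ which projects into $D$ is the graph $z=Z$ of a $1$-Lipschitz function on $D$. For a regular sheet covering $D$, the map $\pr G$ is a diffeomorphism from the preimage of $D$ onto $D$.
\item If two sheets over $D$ differ by at most $\kappa$ as maps on $R$, then their functions differ by at most $2\kappa$ at points farther than $\kappa$ from $\partial D$.
\item Let $AB$ and $\tilde A\tilde B$ be sheets over $D$ with the same function $Z$, and suppose that $A=\tilde A$ or $B=\tilde B$. Then there is a null set $E\subset D$ such that
\[
  \pr\bigl(A(\sigma)B(\tau)\bigr)=\pr\bigl(\tilde A(\tilde\sigma)\tilde B(\tilde\tau)\bigr)\in D\setminus E
\]
implies $A(\sigma)=\tilde A(\tilde\sigma)$ and $B(\tau)=\tilde B(\tilde\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
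A regular sheet is an immersion whose position is close to $1$ and whose normal $AkB$ is close to $k$. So its tangent planes are close to $V$, however small the angle between $X$ and $Y$ may be. Thus $\pr G$ is a local diffeomorphism whose Jacobian has one sign. By the winding number condition, each point of $D$ has exactly one preimage. This proves (1) for regular sheets, and the graph property passes to uniform limits. Assertion (2) follows from (1).

For (3), consider the points $(\sigma,\tau)$ where $A'$ or $B'$ fails to exist or to have the required form, or where the Jacobian of $\pr(AB)$ vanishes. By the area formula their image under $\pr(AB)$ is a null set. Let $E$ consist of this set, the corresponding set for $\tilde A\tilde B$, and the points where $Z$ is not differentiable. Over a point of $D\setminus E$, both $AkB$ and $\tilde Ak\tilde B$ are the unit normal of the graph which is close to $k$. Since also $AB=\tilde A\tilde B$ there, we get
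\[
  AkA^{-1}=\tilde Ak\tilde A^{-1},\qquad B^{-1}kB=\tilde B^{-1}k\tilde B
\]
at the given parameters. The derivative of $B^{-1}kB$ is $2k\times(e_2+\beta_Be_1)+O(r_0)$, which lies in a fixed open half-space. So $\tau\mapsto B^{-1}kB$ is injective. If $B=\tilde B$, then $\tau=\tilde\tau$, and the conclusion follows. The case $A=\tilde A$ is the same.
\end{proof}

\subsection{Returns}

\begin{lemma}\label{lem:nocross}
There is $\theta_0>0$ such that $a(s')\ne a(s)e^{\psi e_2}$ whenever $s,s'\ge-1$, $s\ne s'$ and $|\psi|\le\theta_0$.
\end{lemma}

\begin{proof}
Since $a$ is injective, we need only consider $\psi\ne0$. Choose $t_*>-2$ with $\beta(t_*)=0$, and set
\[
  A(\sigma)=a(s)^{-1}a(s+\sigma),\qquad B(\tau)=b(t_*+\tau)b(t_*)^{-1}.
\]
Then $B(\tau)=e^{\tau e_2}+O(\tau^2)$. Also $z(B(\tau))=O(\tau^3)$, because $B''(0)=Y'(t_*)-1$ is orthogonal to $k$. In \eqref{eq:model} we have $y(\tau)=O(\tau^2)$. Hence, on a small square independent of $s$, the norm of $\pr(AB)$ is comparable to $|\sigma|+|\tau|$, and $AB$ covers a fixed disc about $0$. Its normal is $k+O(|\sigma|+|\tau|)$. So its function $Z$ satisfies $Z(0)=0$ and $|\nabla Z(v)|\le C|v|$.

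Suppose that $a(s')=a(s)e^{\psi e_2}$ with $\psi$ small, and set
\[
  P(u)=a(s)^{-1}a(s'+u),\qquad H(u)=z(P(u))-Z(\pr P(u)).
\]
We have $z(P(0))=0$ and $\pr P(0)=\pr B(\psi)+O(\psi^2)$, and $B(\psi)$ lies on the graph. Therefore $H(0)=O(\psi^3)$. Let $|u|\le c|\psi|$ with $c$ small. Then $H(u)=O(\psi^2)$. The point $A(\sigma)B(\tau)$ of the graph over $\pr P(u)$ has $\tau$ between $\psi/2$ and $2\psi$. Up to a factor close to $1$ and an error $O(\psi^2)$, the derivative $H'(u)$ equals
\[
  \inner{P'}{AkB}=\inner{X(s'+u)}{B^{-1}kB}+O(\psi^2)
  =2\tau\inner{e_1}{k\times e_2}+O(\psi^2).
\]
So $|H'|$ is at least a constant multiple of $|\psi|$ for $|u|\le c|\psi|$. If $\psi$ is small enough, $H$ has a zero in this interval. At that zero $f(s'+u,t_*)=f(s+\sigma,t_*+\tau)$ with $\tau\ne0$, a contradiction.
\end{proof}

Set $n=k\times e_2$ and $\xi=\inner{e_1}{n}\ne0$. The surface
\[
  N=\{e^{hk}e^{\psi e_2}\,;\,|h|,|\psi|<\theta_0\}
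\]
has normal $n$ at $1$. After decreasing $\theta_0$, a smooth defining function of $N$ increases at a definite rate along all $a$-arcs in a fixed neighborhood of $N$. In particular we may assume:
\begin{equation}\label{eq:once}
  \text{an $a$-arc of parameter length at most $\theta_0$ meets $N$ at most once.}
\end{equation}

A \emph{return} is a pair $s\ne s'$ such that $a(s)^{-1}a(s')=e^{hk}e^{\psi e_2}\in N$. We call $h$ its \emph{height}. By Lemma~\ref{lem:nocross}, $h\ne0$ if $s,s'\ge-1$. By transversality a return continues uniquely to a smooth family $s'=\varphi(s)$. Differentiating, we find
\[
  h'k+\psi'e_2=-e^{-hk}X(s)e^{hk}+\varphi'\,e^{\psi e_2}X(s')e^{-\psi e_2}.
\]
The components along $n$, $k$ and $e_2$ give
\begin{equation}\label{eq:ode}
  \varphi'=1+O(|h|+\psi^2),\qquad h'=\xi\varphi'\sin2\psi,\qquad |\psi'|\le C .
\end{equation}
We may assume that $1/2\le\varphi'\le2$.

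Let $s,s'\ge0$ and $|h|,|\psi|\le\theta_0/2$. By \eqref{eq:ode}, during a time $c|\psi|$ in either direction $h$ is monotone and changes by at least a constant multiple of $\psi^2$. Since $h$ cannot vanish, we obtain an estimate of the type of Glaeser's inequality:
\begin{equation}\label{eq:glaeser}
  \psi^2\le C|h|,\qquad\text{and hence}\qquad |a(s')-a(s)|\le C\sqrt{|h|}.
\end{equation}
Fix $\eta_0<\theta_0/2$ so small that $|h|\le\eta_0$ and \eqref{eq:glaeser} imply $|\psi|<\theta_0/2$. We call a return \emph{close} if $s,s'\ge0$, $|h|\le\eta_0$ and $|\psi|\le\theta_0/2$. A close return continues forward through close returns as long as $|h|\le\eta_0$.

Let $\Pi(x)=xe_2x^{-1}$ be the Hopf map onto $S^2$, and set $\gamma=\Pi\circ a$. Then $\gamma'$ is a non-zero constant multiple of $aka^{-1}$. For a return,
\begin{equation}\label{eq:offset}
  \gamma(s')=\cos2h\;\gamma(s)+\sin2h\;a(s)na(s)^{-1}.
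\end{equation}
Thus $\gamma(s')$ lies on the normal geodesic of $\gamma$ at $s$, at signed distance $2h$.

\begin{lemma}\label{lem:holder}
There is $\theta_1>0$ such that $|x-x'|^2\le C|\Pi(x)-\Pi(x')|$ for all $x,x'$ in the closure of $a([1,\infty))$ with $|x-x'|\le\theta_1$.
\end{lemma}

\begin{proof}
It suffices to treat nearby points $x=a(s)$ and $x'=a(s')$. Write $x^{-1}x'=e^ve^{\psi e_2}$ with $v$ a small imaginary quaternion orthogonal to $e_2$. Then $|v|$ is comparable to $|\Pi(x)-\Pi(x')|$. Changing $s'$ by $O(|v|)$, we reach a point of $N$ with coordinates $O(|v|)$ and $\psi+O(|v|)$. This point is either $1$ or comes from a return. In both cases \eqref{eq:glaeser} gives $\psi^2\le C|v|$.
\end{proof}

\subsection{Diverging families}

\begin{definition}
Let $\ell>0$ and $0<\eps<\eta\le\eta_0$. An \emph{$(\eps,\eta)$-family} is a continuous family of close returns $(s,\varphi(s))$, with $s$ in a compact interval $I$, such that
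\begin{enumerate}
\item $|h|\le\eta$ on $I$;
\item $|h|=\eta$ at one endpoint of $I$, called the \emph{head};
\item $|h|\le\eps$ on a subinterval of length $\ell$ at the other end, called the \emph{tail}.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:diverge}
There is $\ell>0$ such that, for all sufficiently small $\eta$, there exist $(\eps,\eta)$-families for every $\eps\in(0,\eta)$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the compact set of limit points of $a(s)$ as $s\to\infty$. For $x\in\Lambda$, let $U$ be the closed ball of radius $\theta_1/2$ about $x$. Use $u=\inner{\cdot}{xkx^{-1}}$ and $v=\inner{\cdot}{xnx^{-1}}$ as coordinates on $S^2$ near $\Pi(x)$, and let $S$ be the square $|u|,|v|\le d$.

If $s\ge1$, $a(s)\in U$ and $\gamma(s)\in S$, then $|a(s)-x|\le C\sqrt d$ by Lemma~\ref{lem:holder}. Fix $d$ small, independently of $x$. Then $a$ cannot leave $U$ while $\gamma$ stays in $S$, and during that time $\gamma$ has slope at most $1/10$. By a \emph{strand} we mean a maximal arc of this kind, with parameters greater than $1$, which meets $\{|v|\le d/2\}$. A strand is a graph over $|u|\le d$. Choose $\ell$, independently of $x$, so that the part of a strand over $|u|\le d/4$ has parameter length at least $\ell$.

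An $(\eps,\eta)$-family can be truncated to an $(\eps,\eta')$-family whenever $\eps<\eta'<\eta$. So if the assertion fails, then for every $\eta\le\eta_0$ there is $\eps(\eta)\in(0,\eta)$ for which no $(\eps(\eta),\eta)$-family exists.

Fix a small $\eta$. By compactness, two far apart pieces of $a$ of parameter length $\ell+2$ can be found which are as uniformly close as we please. They give a family of close returns over an interval $[s_1,s_1+\ell]$ with $|h|\le\eps(\eta)$. This family continues over $[s_1,\infty)$ with $|h|<\eta$. Its map $\varphi$ is a diffeomorphism between two half-lines, and $h$ has a constant sign. Put $\eps'=\eps(|h(s_1)|)$. Every subinterval of length $\ell$ contains a point where $|h|>\eps'$, since otherwise we would find an $(\eps',|h(s_1)|)$-family by going backward from it.

Now apply $\varphi$ to the part over $|u|\le3d/4$ of a strand with large parameters. By \eqref{eq:glaeser} and \eqref{eq:offset}, we obtain a piece of another graph of the same kind. Over $|u|\le d/2$ the new graph is within $C\eta$ of the old one, and lies on the side determined by the sign of $h$. The area between the two is bounded below by a positive number depending only on $\eps'$ and $d$. The map $\varphi^{-1}$ moves strands in the opposite direction.

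Start from a strand which passes close to $\Pi(x)$, and iterate $\varphi$ and $\varphi^{-1}$. By the area bound, the graphs leave $\{|v|\le d/2\}$, one sequence upward and the other downward, after a bounded number of steps. The initial strand can have arbitrarily large parameters. So all these iterates are defined, and their parameters can be made arbitrarily large too. Hence $\Pi(\Lambda\cap U)$ is $C\eta$-dense in the square $|u|,|v|\le d/4$. Since $\eta$ is arbitrary, it contains this square.

By Lemma~\ref{lem:holder}, $\Pi$ is injective on the compact set $\Lambda\cap U$. Thus $\Pi\colon\Lambda\to S^2$ is a local homeomorphism from a compact space, and so a covering map. As $S^2$ is simply connected, the Hopf map has a continuous section. This is impossible, because $H_2(S^3)=0$.
\end{proof}

We keep this value of $\ell$ from now on.

\section{Gates}\label{sec:gate}

We now use returns of $b$ to obstruct the families found above. Write $A_s(\sigma)=a(s)^{-1}a(s+\sigma)$.

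\begin{definition}\label{def:gate}
A \emph{forward gate} on $[s_*,\infty)$, where $s_*\ge0$, consists of
\begin{itemize}
\item a rectangle $R=[-r,r]\times[-\delta,\delta]$ with $\delta\le r\le\frac1{12}\min(\ell,\theta_0,r_0)$;
\item a sequence $t_m\to\infty$ with the intervals $[t_m-\delta,t_m+\delta]$ pairwise disjoint, and $b_*\in S^3$, such that $B_m(\tau)=b(t_m+\tau)b_*^{-1}$ converges uniformly on $[-\delta,\delta]$ to an arc $B$ with $B(0)=1$;
\item concentric open discs $D_1,D_2,D_3\subset V$ of radii $\rho,2\rho,3\rho$, and a non-empty open set $W\subset D_1$,
\end{itemize}
such that, for every $s\ge s_*$,
\begin{enumerate}
\item[(G1)] the sheet $A_sB$ covers $D_3$;
\item[(G2)] $\pr(A_s(\sigma)B(\tau))\notin W$ whenever $(\sigma,\tau)\in R$ and $\sigma\le0$.
\end{enumerate}
A \emph{backward gate} is defined by putting $\sigma\ge0$ in (G2).
\end{definition}

\subsection{A gate stops a diverging family}

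\begin{proposition}\label{prop:gate}
Suppose that there is a forward gate on $[s_*,\infty)$. Then for every sufficiently small $\eta$ there is $\eps>0$ such that no $(\eps,\eta)$-family with $s,\varphi(s)\ge s_*$ has its head at the right endpoint. The same holds for a backward gate and the left endpoint.
\end{proposition}

\begin{proof}
We treat the forward case; the other is obtained by reversing the direction of $s$ and $\sigma$.

Take $\eta$ small and discard finitely many $m$. By (G1) and \eqref{eq:glaeser}, for every close return with $s,s'\ge s_*$ and $|h|\le\eta$, the regular sheets
\[
  A_s(\sigma)B_m(\tau)\qquad\text{and}\qquad a(s)^{-1}a(s'+\sigma)B_m(\tau)
\]
cover $D_2$. Denote their functions by $Z^s_m$ and $\tilde Z^s_m$. Along a family they depend continuously on $s$. We may also assume that $\kappa_{lm}:=\max|B_l-B_m|<\rho$ for all $l,m$.

Suppose that there is a sequence of $(\eps,\eta)$-families as in the statement with $\eps\to0$.

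\medskip\noindent\emph{Step 1. The two sheets stay close along the family.}
Fix $l\ne m$. We first note that
\begin{equation}\label{eq:gap}
  \inf_{s\ge s_*}\ \sup_{D_1}|Z^s_l-Z^s_m|>0 .
\end{equation}
Otherwise some limit $A$ of the arcs $A_s$ would give sheets $AB_l$ and $AB_m$ with the same function on $D_1$. By Lemma~\ref{lem:sheet}\,(3) the arcs $B_l$ and $B_m$ would meet, whereas $b$ is injective.

Consider a family over $I$, and the two functions
\[
  \tilde Z^s_m-Z^s_l,\qquad \tilde Z^s_l-Z^s_m
\]
on $I\times D_1$. They have no zeros, because $f$ is injective and $B_l$, $B_m$ come from disjoint intervals. At the midpoint $s$ of the tail, \eqref{eq:ode}, \eqref{eq:glaeser} and Lemma~\ref{lem:sheet}\,(2) show that $\tilde Z^s_l-Z^s_l$ and $\tilde Z^s_m-Z^s_m$ are $O(\sqrt\eps)$ on $D_1$. By \eqref{eq:gap}, if $\eps$ is small then the two functions have opposite signs at some point. Hence they have opposite signs everywhere on $I\times D_1$. Each differs from $\tilde Z^s_m-Z^s_m$ by at most $2\kappa_{lm}$. Therefore, for all but finitely many families in our sequence,
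\begin{equation}\label{eq:squeeze}
  |\tilde Z^s_m-Z^s_m|\le2\kappa_{lm}\qquad\text{on }I\times D_1 .
\end{equation}

\medskip\noindent\emph{Step 2. The limit at the head.}
Let $(s_0,s_0')$ be the return at the head of a family. Along a subsequence of the families,
\[
  a(s_0)^{-1}a(s_0+\sigma)\to A(\sigma),\qquad
  a(s_0)^{-1}a(s_0'+\sigma)\to\tilde A(\sigma)\qquad(|\sigma|\le6r),
\]
and $\varphi(s_0+s)-s_0'$ converges on $[-2r,0]$ to a function $\bar\varphi(s)$ with values in $[-4r,0]$. We have $A(0)=1$, while $\tilde A(0)$ is a point of $N$ with $|h|=\eta$. By \eqref{eq:once}, $\tilde A$ does not pass through $1$. So the closed set
\[
  T=\{\sigma\in[-3r,r]\,;\,A(\sigma)\in\tilde A([-6r,6r])\}
\]
does not contain $0$.

Pass to the limit in \eqref{eq:squeeze}, and then let $l,m\to\infty$. We find that, for each $s\in[-2r,0]$, the two sheets
\[
  G_s=A(s)^{-1}A(s+\sigma)B(\tau),\qquad A(s)^{-1}\tilde A(\bar\varphi(s)+\sigma)B(\tau)
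\]
have the same function on $D_1$. By Lemma~\ref{lem:sheet}\,(3) there is a null set $E_s$ such that
\begin{equation}\label{eq:T}
  \pr G_s(\sigma,\tau)\in D_1\setminus E_s\quad\Longrightarrow\quad s+\sigma\in T .
\end{equation}
Choose $v_-\in D_1\setminus E_{-2r}$ and $v_+\in W\setminus E_0$. For $s=-2r$, every preimage of $v_-$ gives a negative element $s+\sigma$ of $T$. For $s=0$, every preimage of $v_+$ gives a positive one, since (G2) passes to the limit. So $0$ lies in an interval $(\sigma_1,\sigma_2)$ which is disjoint from $T$ and has both endpoints in $T$.

\medskip\noindent\emph{Step 3. The arc $A$ is geodesic on $[\sigma_1,\sigma_2]$.}
Join $(-2r,v_-)$ to $(0,v_+)$ by a segment in $[-2r,0]\times D_1$. The sheets $G_s$ are uniform limits of regular sheets which cover $D_2$ and depend continuously on $s$. For those sheets, each point $(s,v)$ of the segment has a unique preimage $(\sigma,\tau)$, and $s+\sigma$ is continuous along the segment. Its limit values at the two ends are at most $\sigma_1$ and at least $\sigma_2$, respectively. By the intermediate value theorem and compactness, for each $\sigma_0\in(\sigma_1,\sigma_2)$ there are $s$ and $\tau_0$ with
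\[
  \pr G_s(\sigma_0-s,\tau_0)\in D_1 .
\]
By (G1) this parameter point is interior to $R$. By \eqref{eq:T}, a neighborhood of it is mapped into the null set $E_s$. The area formula shows that the Jacobian of $\pr G_s$ vanishes almost everywhere on that neighborhood. This means that $\alpha_A(\sigma)\beta_B(\tau)=1$ for almost all $(\sigma,\tau)$ near $(\sigma_0,\tau_0)$.

Hence $\alpha_A$ is almost everywhere constant near $\sigma_0$, and by \eqref{eq:cones} the constant is $\alpha_+$ or $\alpha_-$. By connectedness it is the same constant $\alpha_0$ on all of $(\sigma_1,\sigma_2)$. Thus $A(\sigma)=e^{\sigma w}$ there, with $w=e_1+\alpha_0e_2$.

\medskip\noindent\emph{Step 4. Conclusion.}
The arc $\tilde A$ passes through $e^{\sigma_1w}$ and $e^{\sigma_2w}$, and $\tilde Aw\tilde A^{-1}=w$ at both points. On the other hand,
\[
  (\tilde Aw\tilde A^{-1})'=2(\alpha_0-\alpha_{\tilde A})\,\tilde A(e_1\times e_2)\tilde A^{-1}.
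\]
Here $\alpha_0-\alpha_{\tilde A}$ does not change sign, and $\tilde A$ is close to $1$. Integrating the $k$-component, we get $\alpha_{\tilde A}=\alpha_0$ between the two points. So $\tilde A$ contains the short geodesic from $e^{\sigma_1w}$ to $e^{\sigma_2w}$, and passes through $1$. This contradicts Step 2.
\end{proof}

\subsection{Existence of gates}

\begin{lemma}\label{lem:gate}
Suppose that $\beta$ converges in the mean neither to $\beta_+$ nor to $\beta_-$. Then there are a forward gate and a backward gate on $[0,\infty)$.
\end{lemma}

\begin{proof}
Choose $\eps_0>0$ with $\limsup_{t\to\infty}\int_t^{t+1}|\beta-\beta_\pm|>12\eps_0$ for both signs. In this proof constants may depend on $\eps_0$, but not on the small number $\delta<1$. Set
\[
  \mu(t)=\delta^{-2}\int_{-\delta}^{\delta}(\delta-|\tau|)\,\beta(t+\tau)\,d\tau .
\]
If $\mu>\beta_+-4\eps_0$ for all large $t$, then
\[
  \int_t^{t+1}(\beta_+-\beta)\le\int_{t-\delta}^{t+1+\delta}(\beta_+-\mu)\le12\eps_0
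\]
for all large $t$, contrary to our choice. The same applies at $\beta_-$. So the continuous function $\mu$ takes values in $[\beta_-+4\eps_0,\beta_+-4\eps_0]$ at arbitrarily large times.

There are then $t_m\to\infty$ with
\[
  \mu(t_m)\in[\beta_-+2\eps_0,\beta_+-2\eps_0],\qquad \liminf\mu'(t_m)\ge0 .
\]
Indeed, otherwise $\mu$ would eventually decrease at a definite rate whenever it lies in this larger interval, and so would leave it for good. Passing to a subsequence, we obtain arcs $B_m\to B$ as in Definition~\ref{def:gate}. With $y(\tau)=\int_0^\tau\beta_B$, put
\[
  \bar\beta=\frac{y(\delta)-y(-\delta)}{2\delta},\qquad
  \lambda=\frac{y(\delta)+y(-\delta)}2 .
\]
Then $\lambda=\frac12\delta^2\lim\mu'(t_m)\ge0$. The weight in the definition of $\mu$ is at most twice the uniform weight, so $\bar\beta\in[\beta_-+\eps_0,\beta_+-\eps_0]$. By \eqref{eq:cones},
\begin{equation}\label{eq:margin}
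  1-\bar\alpha\bar\beta\ge c\qquad\text{for all }\bar\alpha\in[\alpha_-,\alpha_+].
\end{equation}

Set $r=(1+2\max|\beta_\pm|)\delta$. For any $a$-arc $A$ with $A(0)=1$, let
\[
  L(\sigma,\tau)=\bigl(\sigma+y(\tau)\bigr)e_1+\bigl(\tau+x(\sigma)\bigr)e_2
\]
be the principal part of \eqref{eq:model}. Write $x(\sigma)=\bar\alpha\sigma$, where $\bar\alpha\in[\alpha_-,\alpha_+]$ depends on $\sigma$. On the sides $\tau=\pm\delta$ of $R$,
\[
  L-\lambda e_1=(\sigma\pm\bar\beta\delta)(e_1+\bar\alpha e_2)\pm\delta(1-\bar\alpha\bar\beta)e_2 ,
\]
which has norm at least $c\delta$ by \eqref{eq:margin}. On the sides $\sigma=\pm r$, the coefficient of $e_1$ in $L-\lambda e_1$ has absolute value at least $\delta$. These estimates persist as we deform $x$ linearly to $0$ and $y$ linearly to $\lambda+\bar\beta\tau$. So $L(\partial R)$ has winding number $\pm1$ about $\lambda e_1$. It stays at distance at least $4\rho$ from this point, where $\rho$ is a constant multiple of $\delta$. We take $\lambda e_1$ as the center of the three discs. The error in \eqref{eq:model} is $O(\delta^2)$, so (G1) holds when $\delta$ is small.

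For (G2), put $v_0=(\lambda+\rho/2)e_1$. Let $\sigma\le0$, and write $L(\sigma,\tau)-v_0=d_1e_1+d_2e_2$ and $y(\tau)=\tilde\beta\tau$ with $\tilde\beta\in[\beta_-,\beta_+]$. Then $\tau=d_2-\bar\alpha\sigma$, and
\[
  \lambda+\rho/2+d_1=(1-\bar\alpha\tilde\beta)\sigma+\tilde\beta d_2\le\tilde\beta d_2 .
\]
Since $\lambda\ge0$, we get $|L(\sigma,\tau)-v_0|\ge c\rho$. So, for small $\delta$, a small disc $W$ about $v_0$ satisfies (G2).

For a backward gate, choose $t_m$ with $\limsup\mu'(t_m)\le0$. Then $\lambda\le0$, and we use $v_0=(\lambda-\rho/2)e_1$.
\end{proof}

\begin{proposition}\label{prop:parallel}
The maps $X$ and $Y$ converge in the mean to parallel non-zero vectors.
\end{proposition}

\begin{proof}
By Propositions~\ref{prop:diverge} and \ref{prop:gate}, there cannot be both a forward and a backward gate on $[0,\infty)$. So $Y$ converges in the mean to a vector $Y_\infty$, by Lemma~\ref{lem:gate}. By \eqref{eq:swap}, $X$ converges in the mean to a vector $X_\infty$.

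Suppose that $X_\infty$ and $Y_\infty$ are linearly independent. As $s\to\infty$, $A_s(\sigma)$ converges locally uniformly to $e^{\sigma X_\infty}$. Likewise there are arcs $B_m$ as in Definition~\ref{def:gate} with limit $e^{\tau Y_\infty}$. The map $\pr(e^{\sigma X_\infty}e^{\tau Y_\infty})$ is a diffeomorphism near the origin. Taking a small square $R$ and small discs about $0$, we get a backward gate on $[s_*,\infty)$ for some large $s_*$.

Put $s_\infty=2\pi/|X_\infty|$. Then $A_s(s_\infty)\to1$. So there is a family of close returns, defined for all large $s$, with $\varphi(s)-s\to s_\infty$ and $h(s)\to0$. Since $h\ne0$, for every small $\eta$ there is a last parameter at which $|h|=\eta$. It is the left endpoint and the head of an $(\eps,\eta)$-family for every $\eps$. This contradicts Proposition~\ref{prop:gate}.
\end{proof}

\section{The collapsing case}\label{sec:collapse}

We return to arclength parameters. By Proposition~\ref{prop:parallel}, $X$ and $Y$ converge in the mean to unit vectors $w$ and $\pm w$. To prove Proposition~\ref{prop:quadrant}, it remains to exclude the positive sign. So suppose that both limits equal $w$. Replacing $(a,b)$ by $(ae^{rk},e^{-rk}b)$ for a suitable $r$, we may assume $w=i$. Then, locally uniformly,
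\begin{equation}\label{eq:circle}
  a(s)^{-1}a(s+\sigma)\to e^{i\sigma}\quad(s\to\infty),\qquad
  b(t+\tau)b(t)^{-1}\to e^{i\tau}\quad(t\to\infty).
\end{equation}

\subsection{Cross sections of a thin tube}
For $p\in\C$ with $|p|<1$, set $P(p)=\sqrt{1-|p|^2}+pj$. A point $x$ near the great circle $e^{i\R}$ can be written uniquely as $P(p)e^{i\theta}$ with $\theta\in\R/2\pi\Z$, and then $|xix^{-1}-i|=2|p|$.

Fix a small absolute constant $\kappa$. Suppose that, on intervals $I$ and $J$,
\[
  a(s)=P(p(s))\,e^{i\theta(s)},\qquad b(t)=e^{i\chi(t)}P(q(t)),\qquad |p|,|q|\le\kappa,
\]
with continuous real functions $\theta$ and $\chi$. Write $f=f_1+f_2j$ with $f_1,f_2\in\C$. Multiplying out, we see that $f_1$ has a smooth argument $g$ on $I\times J$ such that
\begin{equation}\label{eq:section}
  g=\theta+\chi+O(|p||q|),\qquad
  f_2=p+q+O(|p||q|)\quad\text{where }g\in2\pi\Z .
\end{equation}
Where $g\in2\pi\Z$, we also have $f=1+O(\kappa)$ and
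\[
  \nu=P(p)\,e^{i(\theta-\chi)}k\,P(q)=ie^{2i\theta}j+O(\kappa).
\]
So $f$ is transversal there to the hemisphere on which $f_1$ is real and positive. Hence the level sets $g=2\pi m$, $m\in\Z$, are smooth curves. On that hemisphere $f_2$ is a coordinate. Since $f$ is an injective immersion, $f_2$ maps each arc of such a level set to a simple regular plane arc. The tangent of the arc in $S^3$ is orthogonal to $\nu$, so
\begin{equation}\label{eq:turn}
  \arg f_2'\equiv2\theta+O(\kappa)\pmod\pi .
\end{equation}

\begin{lemma}\label{lem:turn}
There do not exist a compact arc in a level set $g=2\pi m$ and numbers $\theta_*$ and $\varrho>0$ such that
\begin{enumerate}
\item $|f_2|>\varrho$ at both endpoints, and $\theta-\theta_*$ has opposite signs there;
\item $|f_2|<\varrho$ at all points of the arc where $|\theta-\theta_*|\le2\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The subset $\{|f_2|\ge\varrho\}$ of the arc is the union of two non-empty closed sets, on which $\theta<\theta_*-2\pi$ and $\theta>\theta_*+2\pi$, respectively. Some complementary interval has one endpoint in each. Its image under $f_2$ is a simple arc inside the circle of radius $\varrho$, with both ends on that circle. Close it up by an arc of the circle and apply Hopf's Umlaufsatz. We find that its tangent turns through a net angle of absolute value at most $2\pi$. By \eqref{eq:turn}, this angle has absolute value at least $8\pi-O(\kappa)$, a contradiction.
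\end{proof}

If $I$ lies far enough to the right, \eqref{eq:circle} gives $|\theta(s+\sigma)-\theta(s)-\sigma|\le1/2$ for $0\le\sigma\le1$ and $s,s+\sigma\in I$. Hence
\begin{equation}\label{eq:monotone}
  \theta(s')-\theta(s)\ge\tfrac12(s'-s)-1\qquad(s,s'\in I,\ s\le s').
\end{equation}
The same holds for $\chi$.

\subsection{Proof of Proposition~\ref{prop:quadrant}}

\begin{lemma}\label{lem:converge}
The curves $aia^{-1}$ and $b^{-1}ib$ in $S^2$ have limits at infinity.
\end{lemma}

\begin{proof}
By \eqref{eq:swap} it suffices to treat the first. Suppose that it has two limit points at distance greater than $4d$, where $0<d<\kappa$. Take a large $s_0$, and translate $a$ so that $a(s_0)=1$. At least one of the two limit points is now farther than $2d$ from $i$. So there is an interval $I=[s_-,s_+]$ containing $s_0$, with $|p|\le d$ on $I$ and $|p(s_\pm)|=d$. Moreover $s_-\to\infty$ as $s_0\to\infty$.

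Normalize $\theta(s_0)=0$. By \eqref{eq:monotone}, $|\theta(s)|\le2\pi$ implies $|s-s_0|\le15$. By \eqref{eq:circle} we can therefore fix $s_0$ so large that $|p|<d/4$ wherever $|\theta|\le2\pi$. Then $\theta(s_-)<0<\theta(s_+)$, again by \eqref{eq:monotone}.

Next put $K=2+\max_I|\theta|$ and $J=[t_0-K,t_0+K]$, and translate $b$ so that $b(t_0)=1$. As $t_0\to\infty$, we have $q\to0$ and $\chi(t)-(t-t_0)\to0$ uniformly on $J$. For large $t_0$, the function $g$ is negative on the lower side of $I\times J$ and positive on the upper side. So $\{g=0\}$ contains an arc joining the sides $s=s_-$ and $s=s_+$. By \eqref{eq:section}, $|f_2-p|<d/4$ on this arc. This contradicts Lemma~\ref{lem:turn} with $\theta_*=0$ and $\varrho=d/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quadrant}]
Translate $a$ and $b$ so that both limits in Lemma~\ref{lem:converge} equal $i$. Then $p$ and $q$ are defined on half-lines and tend to $0$. By \eqref{eq:monotone}, $\theta$ and $\chi$ tend to $+\infty$. Neither $p$ nor $q$ vanishes identically on a half-line, since $a$ and $b$ are injective. Choose $I=[s_1,\infty)$ and $J=[t_1,\infty)$ on which $|p|,|q|\le\kappa$, with $p(s_1)\ne0$ and $q(t_1)\ne0$.

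The function $g$ tends to $+\infty$ at infinity in $I\times J$. So for every large integer $m$, the level set $g=4\pi m$ contains an arc joining the side $s=s_1$ to the side $t=t_1$. The function $\theta-2\pi m$ has opposite signs at its endpoints. By \eqref{eq:section}, the values of $f_2$ at the endpoints tend to $p(s_1)$ and $q(t_1)$ as $m\to\infty$. At the points of the arc where $|\theta-2\pi m|\le2\pi$, both $s$ and $t$ tend to infinity with $m$. So $f_2$ tends uniformly to $0$ at these points.

For large $m$ this contradicts Lemma~\ref{lem:turn}, with $\theta_*=2\pi m$ and $2\varrho=\min(|p(s_1)|,|q(t_1)|)$. The positive sign is thus excluded.
\end{proof}

\section{Examples}

The following examples show that the theorems are sharp.

\begin{example}[Hopf tori and Hopf cylinders; see \cite{S}, \cite{P}]\label{ex:hopf}
The preimage of a regular curve in $S^2$ under a Hopf map is a flat surface, on which the fibers are closed asymptotic curves. A simple closed curve gives an embedded flat torus. A simple curve with infinite length in both directions, such as a spiral between two parallel circles, gives a complete embedded flat cylinder. So both cases of Theorem~\ref{thm:main} occur. If we insert finitely many ordinary cusps in a compact part of the spiral, we obtain a complete flat front with cuspidal edges and two embedded ends, as in Theorem~\ref{thm:front}.
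\end{example}

\begin{example}[Large embedded discs]\label{ex:disc}
Define a Bianchi pair $(a_\eps,b_\eps)$ by
\begin{align*}
  X(s)&=\cos(2\eps s)\,i-\sin(2\eps s)\,j, & a_\eps(0)&=e^{-\eps j/2},\\
  Y(t)&=\cos(2\sqrt2\,\eps t)\,j-\sin(2\sqrt2\,\eps t)\,i, & b_\eps(0)&=e^{-\eps i/\sqrt2},
\end{align*}
and put $f_\eps=a_\eps b_\eps$. Then $f_0=e^{si}e^{tj}$ is the universal covering of a Clifford torus, with period lattice generated by $(\pi,\pi)$ and $(\pi,-\pi)$. Differentiating \eqref{eq:XY} in $\eps$, one checks that, on compact sets,
\begin{align*}
  a_\eps&=e^{si}\bigl(1+\eps(sk-j/2)\bigr)+O(\eps^2),\\
  b_\eps&=\bigl(1+\sqrt2\,\eps(tk-i/2)\bigr)e^{tj}+O(\eps^2).
\end{align*}
So the signed distance of $f_\eps(s,t)$ from the torus is $\eps(s+\sqrt2\,t)+O(\eps^2)$.

Suppose that $f_\eps$ had double points in a fixed compact set for a sequence of non-zero $\eps\to0$. In the limit, their difference would be a non-zero period on which $s+\sqrt2\,t$ vanishes. There is no such period. Hence $f_\eps$ embeds any given compact set when $\eps\ne0$ is small. Its metric is flat and converges smoothly to $ds^2+dt^2$ on compact sets. Therefore Euclidean discs of every radius, and so all bounded plane domains, embed isometrically in $S^3$.
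\end{example}

\end{document}
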